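\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title[Data Assimilation: Linear Response, Moments]{Linear Response to All Orders for the 2D Stochastic Navier--Stokes Equations with No-Slip Walls Via Continuous Data Assimilation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Linear Response, Stationary Measures, Continuous Data Assimilation, Navier--Stokes Equations, No-Slip Boundary Conditions, Moment Bounds}
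\thanks{MSC 2020 Classification: 35Q30, 35R60, 37L40, 60H15, 76D06}

\begin{document}

\begin{abstract}
We study the 2D Navier--Stokes equations in a bounded no-slip domain, driven by a white-in-time force whose coefficients decay at most polynomially. We prove that the stationary statistics are infinitely differentiable functions of the viscosity and of the deterministic force, at every Reynolds number. For the law of finitely many modes, this holds in total variation. The proof couples the flow to a data assimilation system run with an incorrect, complex viscosity, and absorbs the feedback into the noise. To control the cost of the feedback, we show that the enstrophy has finite moments of every order, uniformly in time. To our knowledge, neither the first derivative with respect to the viscosity nor these moment bounds were previously available for no-slip flows at large Reynolds number.
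\end{abstract}

\maketitle

\section{Introduction}\label{secInt}

Predictions about a turbulent flow are predictions about averages, and the physical parameters that enter them are never known exactly. It is therefore important to know how the averages react when a parameter is changed. \textit{Linear response theory} assumes that they react differentiably. This is not a consequence of the differentiability of solutions, since the derivative of a chaotic trajectory grows exponentially in time. In this paper, we justify the assumption, to all orders, for a randomly forced fluid confined by rigid walls. We consider
\begin{equation}\label{NSEpre}
\partial_t u+(u\cdot\nabla)u+\nabla p=\nu\triangle u+f+\partial_tW,\qquad \nabla\cdot u=0,\qquad u|_{\partial D}=0,
\end{equation}
where $D$ is a bounded planar domain and $W$ is a Wiener process. We ask how the stationary measure depends on $\nu$ and $f$.

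The ergodic theory of \eqref{NSEpre} is well developed (see, e.g., \cite{FM,EMS,Mat,GM,KS}), and continuity of the stationary measure with respect to parameters is treated in \cite{KS}. Hairer and Majda \cite{HMaj} proved the existence of a first derivative, for differentiable observables, in the periodic setting. Their result allows very degenerate noise. Carigi, Kuna, and Br\"ocker \cite{CKB} obtained differentiability for less regular observables when the force is perturbed within the range of the noise, and H\"older continuity for more general perturbations of the force. For no-slip flows outside the small-data regime, we know of no result that gives even one derivative with respect to the viscosity.

There is a specific obstruction. The standard bound for the linearized flow is $\exp(c\nu^{-1}\int\|\nabla u\|_{L^2}^2\,dt)$, and this is known to be integrable only when the Reynolds number is small. On the torus, the enstrophy balance gives a better bound. A wall creates vorticity, and the balance is lost. For the same reason, only moments of logarithmic type have been obtained for $\sup_t\|\nabla u\|_{L^2}$ in bounded domains \cite{KV,KUZ} (these works allow multiplicative noise), and numerical error analyses have had to rely on stopping times \cite{BP}.

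Our starting point is an idea of Carlson, Hudson, and Larios \cite{CHL}. They ran the continuous data assimilation algorithm of Azouani, Olson, and Titi \cite{AOT} with an incorrect viscosity. They showed that the resulting error remains proportional to the error in the viscosity for all large times, and they studied the corresponding sensitivity equations. They then used the size of the feedback to recover the true viscosity. That recovery problem has since been analyzed in \cite{Mar,BH,MSW}, sensitivities of assimilated systems are studied further in \cite{NW}, and statistical estimators of the viscosity are given in \cite{CGH,NS}.

We use the idea in the opposite direction. Since the feedback is small and acts on finitely many modes, it can be regarded as part of the noise. By Girsanov's theorem, the assimilated solution, suitably reweighted, then has exactly the law of the flow with the incorrect viscosity. Unlike that flow, it stays close to the reference solution, and it can be differentiated any number of times.

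This argument requires enough observed modes to resolve the flow on all but a very unlikely event. We therefore prove a new a priori estimate. If the energy and the length of the time interval are of order $n$, then the enstrophy is at most $\exp(C\sqrt n\log n)$. Since the energy exceeds this order with probability only $e^{-cn}$, all moments of the enstrophy are finite (Theorem~\ref{thmMoments}). The main result, Theorem~\ref{thmMain}, then states that averages of smooth observables, and of arbitrary bounded Borel functions of finitely many modes, are $C^\infty$ functions of the parameters. Theorem~\ref{thmMoments} allows degenerate noise. Theorem~\ref{thmMain} requires that every mode be forced.

Several of our tools come from elsewhere. Absorbing a feedback into the noise is the asymptotic coupling method \cite{EMS,Mat,KS}, which was combined with nudging in \cite{GMR}. For finite-dimensional diffusions, Ni \cite{Ni} combined a damped tangent equation with a likelihood ratio to compute responses. Gaining a small factor in a commutator from an analytic family of operators goes back to Rochberg and Weiss \cite{RW}. Propagating a slightly stronger norm, with an exponent that depends on the size of the solution, was used in a different setting by Barker and Prange \cite{BaP}.

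Section~\ref{secPre} collects notation and standard facts. In Section~\ref{secMoments}, we bound the enstrophy. In Section~\ref{secDA}, we estimate the error of data assimilation, first with the correct viscosity and then with an incorrect one. In Section~\ref{secSens}, we prove the main theorem and give a formula for the first derivative.

\section{Preliminaries}\label{secPre}

Let $D\subset\mathbb R^2$ be a bounded domain with smooth boundary. Let $H$ and $V$ be the closures in $L^2$ and $H^1$ of the smooth, compactly supported, divergence-free vector fields. Let $A$ be the Stokes operator, with eigenvalues $0<\lambda_1\le\lambda_2\le\cdots$ and orthonormal eigenfunctions $e_j$. We write
\[
|u|_s=\|A^{s/2}u\|_{L^2},\qquad |u|=|u|_0,\qquad \|u\|=|u|_1 .
\]
We denote by $P_\Lambda$ the projection onto the $e_j$ with $\lambda_j\le\Lambda$, and set $Q_\Lambda=I-P_\Lambda$. Let $B(u,v)$ be the Leray projection of $(u\cdot\nabla)v$, and let $b(u,v,w)=\int_D(u\cdot\nabla v)\cdot w\,dx$. For complex fields, $B$ and $b$ are extended multilinearly, without conjugation, while all norms are Hermitian.

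We recall from \cite{CF} that $\mathcal D(A^{s/2})\subset H^s(D)$ for $0\le s\le2$, that
\begin{equation}\label{interp}
|u|_{(1-\theta)s+\theta s'}\le|u|_s^{1-\theta}|u|_{s'}^{\theta},\qquad 0\le\theta\le1,
\end{equation}
and that $b(u,v,w)=-b(u,w,v)$ on $V$. Ladyzhenskaya's inequality and the embeddings $H^{1/4}\subset L^{8/3}$, $H^{1/2}\subset L^4$, and $H^{3/2}\subset L^\infty$ give
\begin{align}
|b(w,u,w)|&\le c\,\|u\|\,|w|\,\|w\|,\label{B1}\\
|b(u,v,w)|&\le c\,|u|_{1/2}|v|_{5/4}|w|_{1/4},\label{B2}\\
|B(u,v)|&\le c\,|u|_{1/2}|v|_{3/2},\label{B3}\\
|B(u,v)|+|B(v,u)|&\le c\,\|u\|\,|v|_{3/2}.\label{B4}
\end{align}

Let $\beta=(\beta_j)$ be independent Brownian motions, with a filtration satisfying the usual conditions, and let $W=\sum_j\sigma_j\beta_je_j$. We write \eqref{NSEpre} as
\begin{equation}\label{NSE}
du+\big(\nu Au+B(u,u)\big)dt=f\,dt+dW,\qquad u(0)=u_0 .
\end{equation}
We always assume that
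\begin{equation}\label{N1}
\sum_j\lambda_j\sigma_j^2<\infty .
\end{equation}
In Sections~\ref{secDA} and~\ref{secSens}, we also assume that, for some $a,\sigma_*>0$,
\begin{equation}\label{N2}
\sigma_j\ge\sigma_*\lambda_j^{-a}\qquad\text{for all }j .
\end{equation}
For example, $\sigma_j=\lambda_j^{-a}$ is admissible for every $a>1$. The parameters range over a set
\[
\Theta=\{(\nu,f):\nu_0\le\nu\le\nu_1,\ f\in H,\ |f|\le f_0\},
\]
where $0<\nu_0<\nu_1$ and $f_0$ are arbitrary. Unless stated otherwise, constants depend only on $D$, the noise, and $\Theta$.

The following facts are standard; see \cite{KS,GHZ}. The estimates follow from It\^o's formula for $|u|^2$ and $e^{\gamma_0|u|^2}$, and so are uniform on $\Theta$.

\begin{theorem}\label{thmWP}
For $u_0\in H$, equation \eqref{NSE} has a pathwise unique solution in $C([0,T];H)\cap L^2(0,T;V)$ for all $T$. The solutions form a strong Markov process with at least one stationary measure. If $u_0\in V$, then almost surely $u\in C([0,T];V)\cap L^2(0,T;\mathcal D(A))$. There are constants $\vartheta\in(0,1)$ and $K_0,\gamma_0,C>0$ such that
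\begin{gather}
\E|u(1)|^2\le\vartheta|u_0|^2+K_0,\qquad \E\int_0^1\|u\|^2dt\le C(1+|u_0|^2),\label{lyap}\\
\E e^{\gamma_0|u(t)|^2}\le e^{\gamma_0|u_0|^2}+C,\qquad \int e^{\gamma_0|u|^2}d\mu\le C,\label{expmom}
\end{gather}
for all $t\ge0$ and every stationary measure $\mu$.
\end{theorem}

We write $\cP_t(u_0,\cdot)$ for the law of $u(t)$.

\begin{lemma}\label{lemIto}
There are $\gamma,C>0$ with the following property. Let $s\in[0,1]$, $\rho>0$, and $u_0\in V$ (or $u_0\in H$ if $s=0$). With probability at least $1-e^{-\gamma\rho}$, for all $t\ge0$,
\begin{equation}\label{ito}
|u(t)|_s^2+\frac{3\nu}2\int_0^t|u|_{1+s}^2\le|u_0|_s^2+Ct+\rho+2\int_0^t|b(u,u,A^su)| .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Sigma=1+\sum_j(1+\lambda_j)\sigma_j^2$. By It\^o's formula,
\[
d|u|_s^2+2\nu|u|_{1+s}^2dt=\Big(-2b(u,u,A^su)+2(f,A^su)+\sum_j\lambda_j^s\sigma_j^2\Big)dt+dM,
\]
where $M$ is a continuous local martingale with $d\langle M\rangle\le4\Sigma\lambda_1^{-1}|u|_{1+s}^2dt$. Since $2s\le1+s$, we have $2(f,A^su)\le\frac\nu4|u|_{1+s}^2+C$. If $\gamma=\nu_0\lambda_1/(8\Sigma)$, then $\frac\gamma2\langle M\rangle_t\le\frac\nu4\int_0^t|u|_{1+s}^2$. The claim now follows from the exponential martingale inequality $\PP(\sup_t(M_t-\frac\gamma2\langle M\rangle_t)>\rho)\le e^{-\gamma\rho}$.
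\end{proof}

We use Girsanov's theorem in the following form. The dot denotes the bilinear product of sequences.

\begin{lemma}\label{lemGir}
Let $h=(h_j)$ be progressively measurable, possibly complex, with $\int_0^T|h|_{\ell^2}^2dt\le C_0$ almost surely. Let
\[
Z=\exp\Big(-\int_0^Th\cdot d\beta-\frac12\int_0^Th\cdot h\,dt\Big).
\]
Then $\E|Z|^2\le e^{C_0}$. If $h$ is real, then $\E Z^{-1}\le e^{C_0}$. If, in addition, $v$ is an adapted solution of \eqref{NSE} with the extra force $\sum_j\sigma_jh_je_j$ and with $v(0)=v_0$, then $v(T)$ has law $\cP_T(v_0,\cdot)$ under the probability measure $Z\,d\PP$.
\end{lemma}

\begin{proof}
Both $|Z|^2$ and, for real $h$, $Z^{-1}$ equal a real exponential martingale multiplied by $\exp\int_0^T|h|_{\ell^2}^2$. The last claim is Girsanov's theorem together with uniqueness in law.
\end{proof}

Finally, we recall a classical criterion for smoothness. Let $\Delta_\delta F(s)=F(s+\delta)-F(s)$.

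\begin{lemma}\label{lemDiff}
Let $F$ map an open interval into a Banach space. Suppose that for every $k\ge1$ we have $\|\Delta_\delta^kF(s)\|=O(|\delta|^{k/2})$ as $\delta\to0$, locally uniformly in $s$. Then $F$ is $C^\infty$.
\end{lemma}

\begin{proof}
The case $k=1$ shows that $F$ is continuous. Fix $k$, and fix $\zeta\in C_c^\infty(\mathbb R)$ with integral one. Let
\[
F_\delta(s)=\sum_{j=1}^k(-1)^{j+1}\binom kj\int F(s+j\delta y)\zeta(y)\,dy .
\]
Then $F_\delta=F*\kappa_\delta$, where $\kappa_\delta=\delta^{-1}\kappa(\cdot/\delta)$ for a fixed $\kappa\in C_c^\infty$. Moreover, $F-F_\delta=\pm\int\Delta^k_{\delta y}F\,\zeta(y)\,dy=O(\delta^{k/2})$. Since
\[
F_\delta-F_{\delta/2}=(F-F_{\delta/2})*\kappa_\delta-(F-F_\delta)*\kappa_{\delta/2},
\]
the $m$-th derivative of $F_\delta-F_{\delta/2}$ is $O(\delta^{k/2-m})$, locally uniformly. Summing over dyadic $\delta$ shows that $F\in C^m$ whenever $m<k/2$.
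\end{proof}

\section{Moments of the Enstrophy}\label{secMoments}

Our first result places no lower bound on the noise coefficients.

\begin{theorem}\label{thmMoments}
Assume \eqref{N1}, and let $1\le p<\infty$. For every $u_0\in V$ and every stationary measure $\mu$,
\[
\sup_{t\ge0}\ \E\sup_{t\le t'\le t+1}\|u(t')\|^p<\infty,\qquad\int\|u\|^p\,d\mu<\infty .
\]
The bounds are uniform for $(\nu,f)\in\Theta$ and for $u_0$ in bounded subsets of $V$.
\end{theorem}

The energy is a critical quantity in two dimensions, and the nonlinear term conserves it. The idea of the proof is that the nonlinear term almost conserves the subcritical norm $|u|_\eps$, with a defect proportional to $\eps$.

\begin{lemma}\label{lemComm}
There is a constant $c_*$, depending only on $D$, such that for all $\eps\in(0,\frac14]$ and $u\in\mathcal D(A)$,
\begin{equation}\label{comm}
|b(u,u,A^\eps u)|\le c_*\,\eps\,|u|\,|u|_{1+\eps}^2 .
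\end{equation}
\end{lemma}

\begin{proof}
By density, we may assume that $u$ is a finite combination of eigenfunctions. Let $v=A^{\eps/2}u$ and
\[
\Phi(z)=b(u,A^{-z}v,A^zv),\qquad z\in\mathbb C .
\]
This is a finite sum of exponentials, so it is entire and bounded on vertical strips. By the antisymmetry of $b$, it is odd. Also, $\Phi(\eps/2)=b(u,u,A^\eps u)$.

On the line $\operatorname{Re}z=\frac18$, we have $|A^{-z}v|_{5/4}=|v|_1$ and $|A^zv|_{1/4}=|v|_{1/2}$. Hence \eqref{B2} gives
\[
|\Phi(z)|\le c\,|u|_{1/2}\,|u|_{1+\eps}\,|u|_{1/2+\eps}\le c\,|u|\,|u|_{1+\eps}^2=:M .
\]
In the last step we used \eqref{interp} between the indices $0$ and $1+\eps$; the two exponents of $|u|_{1+\eps}$ add up to one. Since $\Phi$ is odd, the same bound holds on $\operatorname{Re}z=-\frac18$, and $\Phi(z)/z$ is entire. By the three lines theorem, $|\Phi(z)/z|\le8M$ for $|\operatorname{Re}z|\le\frac18$. Taking $z=\eps/2$ proves the lemma.
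\end{proof}

\begin{lemma}\label{lemSub}
There is a constant $C$ such that for all $\eps\in(0,\frac14]$ and $u\in\mathcal D(A)$,
\begin{equation}\label{sub}
|b(u,u,Au)|\le\frac\nu4|Au|^2+\big(C|u|_\eps\big)^{4/\eps}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta=\eps/(2-\eps)$. By \eqref{B3}, and by \eqref{interp} between the indices $\eps$ and $2$,
\[
|b(u,u,Au)|\le c\,|u|_{1/2}|u|_{3/2}|Au|\le Y|Au|^{2-\eta},\qquad Y:=c\,|u|_\eps^{1+\eta}.
\]
If $Y\le\frac\nu4|Au|^\eta$, we are done. Otherwise $|Au|<(4Y/\nu)^{1/\eta}$, so the right side is at most $\frac\nu4(4Y/\nu)^{2/\eta}$. Since $2(1+\eta)/\eta=4/\eps$ and $2/\eta\le4/\eps$, this is at most $(C|u|_\eps)^{4/\eps}$.
\end{proof}

\begin{proposition}\label{propTail}
There are $K\ge1$ and $n_0\ge3$ such that the following holds for every real $n\ge n_0$. If $\|u_0\|^2\le n$, then with probability at least $1-3e^{-\gamma n}$,
\begin{equation}\label{Ln}
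\sup_{t\le n}\|u(t)\|^2+\int_0^n|Au|^2dt\le L_n:=\exp\big(K\sqrt n\log n\big).
\end{equation}
\end{proposition}

\begin{proof}
Note that $|u_0|_s^2\le Cn$ for all $s\in[0,1]$. We apply Lemma~\ref{lemIto} three times with $\rho=n$, and work on the intersection of the three events.

First take $s=0$. The nonlinear term vanishes, so $|u(t)|^2\le K_1n$ on $[0,n]$ for a constant $K_1$.

Next take $s=\eps$, where
\[
\eps=\frac{\nu_0}{4c_*\sqrt{K_1n}} .
\]
This number is deterministic, and it is at most $\frac14$ if $n_0$ is large. By \eqref{comm}, we have $2|b(u,u,A^\eps u)|\le\frac\nu2|u|_{1+\eps}^2$ almost everywhere on $[0,n]$. This term is absorbed by the left side of \eqref{ito}. Hence $|u(t)|_\eps^2\le K_2n$ on $[0,n]$, with $K_2$ independent of $n$.

Finally take $s=1$. By \eqref{sub}, for $t\le n$,
\[
\|u(t)\|^2+\nu\int_0^t|Au|^2\le Cn+2n\,(C^2K_2n)^{2/\eps}.
\]
Since $1/\eps$ is a constant multiple of $\sqrt n$, this implies \eqref{Ln}.
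\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMoments}]
It suffices to show that, for all large $n$ and all $t\ge0$,
\begin{equation}\label{window}
\PP\Big(\sup_{t\le t'\le t+1}\|u(t')\|^2>L_n\Big)\le Ce^{-cn},
\end{equation}
because $\sum_nL_{n+1}^{p/2}e^{-cn}<\infty$ for every $p$. Here $C$ and the threshold for $n$ may depend on $\|u_0\|$. For $t\le1$, the bound follows from Proposition~\ref{propTail}.

Let $t\ge1$, and let $\tau=\inf\{t'\ge t-1:\|u(t')\|^2\le n\}$. This is the hitting time of a closed subset of $H$. If $\tau>t$, then $\int_{t-1}^t\|u\|^2\ge n$. By \eqref{expmom}, we have $|u(t-1)|^2\le\nu_0n/2$ outside an event of probability $Ce^{-cn}$. We apply Lemma~\ref{lemIto} from time $t-1$, with $s=0$ and $\rho=\nu_0n/2$. Outside a further event of probability $e^{-cn}$, it gives $\int_{t-1}^t\|u\|^2\le\frac23n+C<n$. Thus $\PP(\tau>t)\le Ce^{-cn}$.

On the event $\{\tau\le t\}$, we have $[t,t+1]\subset[\tau,\tau+n]$. The strong Markov property and Proposition~\ref{propTail} now give \eqref{window}.

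For $t\ge1$, this argument used the initial condition only through \eqref{expmom}. It therefore also applies when $u(0)$ has law $\mu$.
\end{proof}

\begin{remark}\label{remDet}
The two lemmas also improve the deterministic theory. Let $W=0$, $\nu=1$, and $G=|f|\ge2$. On the global attractor, $|u|\le CG$. With $\eps=c/G$ and $c$ small, \eqref{comm} gives $\frac d{dt}|u|_\eps^2+|u|_{1+\eps}^2\le CG^2$. Since trajectories on the attractor are defined and bounded in $V$ for all times, $|u|_\eps\le CG$. In the same way, \eqref{sub} then gives
\[
\|u\|^2\le\exp(CG\log G),
\]
with $C$ depending only on $D$. The usual bound for no-slip flows is $CG^2\exp(CG^4)$; see, e.g., \cite{CF,AOT}.
\end{remark}

\section{Error of Data Assimilation}\label{secDA}

From now on, we assume both \eqref{N1} and \eqref{N2}. The assimilated solutions below are driven by the same noise as the reference solution, and they serve as couplings.

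\subsection{The correct viscosity}

Exponential mixing is well known for each fixed viscosity \cite{Mat,GM,KS}. We need it in total variation and uniformly on $\Theta$, so we include a proof. It uses nudging with a resolution that becomes infinite in finite time, in the spirit of \cite{LR}, followed by the argument of \cite{HM}.

\begin{theorem}\label{thmMix}
For each $(\nu,f)\in\Theta$, there is a unique stationary measure $\mu$, and
\[
\|\cP_t(0,\cdot)-\mu\|_{TV}\le Ce^{-ct}\qquad\text{for all }t\ge0 .
\]
\end{theorem}

\begin{proof}
Let $R=4K_0/(1-\vartheta)$. We first find $\eta\in(0,\frac12)$ such that, for every Borel set $\Gamma\subset H$,
\begin{equation}\label{doeblin}
\cP_1(x,\Gamma)-\cP_1(y,\Gamma)\le1-\eta\qquad\text{whenever }|x|^2+|y|^2\le R .
\end{equation}
Let $u$ start from $x$, and let $\tau=1\wedge\inf\{t:\int_0^t\|u\|^2\ge M\}$. By \eqref{lyap}, we can fix $M$ so that $\PP(\tau<1)\le\frac14$. Put $\Lambda(t)=(1-t)^{-2}$. Let $v$ start from $y$ and solve \eqref{NSE} with the additional force
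\[
-\one_{\{t<\tau\}}\,\nu\Lambda(t)P_{\Lambda(t)}(v-u).
\]
Set $w=v-u$. We have $\|w\|^2+2\Lambda|P_\Lambda w|^2\ge\Lambda|w|^2$. Together with \eqref{B1} and Young's inequality, this gives
\[
\frac d{dt}|w|^2\le\Big(\frac{c^2}\nu\|u\|^2-\nu\Lambda(t)\Big)|w|^2,\qquad t<\tau .
\]
Hence $|w(t)|^2\le C\exp(-\nu_0t/(1-t))$ for $t<\tau$. By \eqref{N2}, the additional force equals $\sum_j\sigma_jh_je_j$, where
\[
\int_0^1|h|_{\ell^2}^2dt\le C\int_0^1\Lambda(t)^{2a+2}e^{-\nu_0t/(1-t)}dt=:C_0<\infty .
\]
In particular, $v$ is a solution on the closed interval $[0,1]$, and $v(1)=u(1)$ on the event $\{\tau=1\}$. By Lemma~\ref{lemGir} and the Cauchy--Schwarz inequality,
\[
\cP_1(x,\Gamma)\le\tfrac14+\PP(v(1)\in\Gamma)\le\tfrac14+e^{C_0/2}\,\cP_1(y,\Gamma)^{1/2}.
\]
So either $\cP_1(x,\Gamma)\le\frac12$ or $\cP_1(y,\Gamma)\ge e^{-C_0}/16=:\eta$. This proves \eqref{doeblin}.

Now let $\theta=\eta/(4K_0)$ and $d(x,y)=\one_{\{x\ne y\}}(1+\theta S)$, where $S=|x|^2+|y|^2$. Let $(x',y')$ be a maximal coupling of $\cP_1(x,\cdot)$ and $\cP_1(y,\cdot)$. By \eqref{lyap},
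\[
\E\,d(x',y')\le\PP(x'\ne y')+\theta\vartheta S+\eta/2 .
\]
If $S\le R$, this is at most $1-\eta/2+\theta\vartheta S$, by \eqref{doeblin}. If $S>R$, it is at most $1+\frac12\theta(1+\vartheta)S$, by the choice of $R$. In both cases $\E\,d(x',y')\le\kappa\,d(x,y)$, where $\kappa<1$ depends only on $\eta$, $\vartheta$, and $K_0$.

Let $\mu$ be any stationary measure. We iterate the coupling, starting from $0$ and from a sample of $\mu$, and use \eqref{expmom}. This gives the estimate at integer times, and hence at all times. Uniqueness follows from the estimate.
\end{proof}

\subsection{An incorrect viscosity}

Fix $(\nu,f)\in\Theta$ and a direction $(\alpha,g)\in\mathbb R\times H$ with $|\alpha|\le1$ and $|g|\le1$. Let $u$ solve \eqref{NSE} with $u_0=0$. For large real $n$, put
\[
L=L_n,\qquad\Lambda=C_1L^2,\qquad r=L^{-2a-1},
\]
where $C_1$ is chosen below. Define the stopping time
\[
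\tau=n\wedge\inf\Big\{t:\|u(t)\|^2+\int_0^t|Au|^2>L\Big\}.
\]
By Proposition~\ref{propTail}, the event $\cG=\{\tau=n\}$ satisfies
\begin{equation}\label{good}
\PP(\cG^c)\le3e^{-\gamma n}.
\end{equation}

We assimilate the data $P_\Lambda u$ into a model with viscosity $\nu+\alpha z$ and force $f+zg$, where $z\in\mathbb C$. We use direct insertion \cite{OT}, which is the limiting case of infinitely strong nudging. Thus $v=u+w$, where $w=Q_\Lambda w$ solves
\begin{equation}\label{weq}
\frac{dw}{dt}+(\nu+\alpha z)Aw+Q_\Lambda\cB(w)=zQ_\Lambda(g-\alpha Au),\qquad w(0)=0,
\end{equation}
with $\cB(w)=B(u,w)+B(w,u)+B(w,w)$. Adding \eqref{NSE} and \eqref{weq}, we find that, on $[0,\tau]$,
\begin{equation}\label{veq}
dv+\big((\nu+\alpha z)Av+B(v,v)\big)dt=(f+zg)\,dt+dW+\sum_j\sigma_jh_je_j\,dt,
\end{equation}
where the feedback $h$ is defined by
\begin{equation}\label{hdef}
\sum_j\sigma_jh_je_j=P_\Lambda\big[z(\alpha Au-g)+\cB(w)\big].
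\end{equation}
We set $h=0$ after time $\tau$.

Let $X$ be the space of $Q_\Lambda$-valued complex fields in $C([0,\tau];V)\cap L^2(0,\tau;\mathcal D(A))$, with norm
\[
\|w\|_X^2=\sup_{t\le\tau}\|w(t)\|^2+\int_0^\tau|Aw|^2dt .
\]
The next theorem is a complex version of the error estimates of \cite{CHL}.

\begin{theorem}\label{thmDA}
There is a choice of $C_1$ such that the following holds for all large $n$. For $|z|\le r$, equation \eqref{weq} has an adapted solution $w^z\in X$, which is real when $z$ is real. Almost surely, the maps $z\mapsto w^z\in X$ and $z\mapsto h^z\in L^2(0,n;\ell^2)$ are holomorphic in $|z|<r$, and
\begin{equation}\label{wbound}
\|w^z\|_X\le C\sqrt L\,|z|\le1,\qquad\int_0^n|h^z|_{\ell^2}^2dt\le1 .
\end{equation}
\end{theorem}

\begin{proof}
Write $\|\cdot\|_2$ for the norm of $L^2(0,\tau;H)$. Let $\mathcal SF$ be the solution of $w'+\nu Aw=Q_\Lambda F$ with $w(0)=0$. Testing with $A\bar w$ gives $\|\mathcal SF\|_X\le C_S\|F\|_2$, where $C_S$ depends only on $\nu_0$. Equation \eqref{weq} is the fixed point problem for the map
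\[
\mathcal T_z(w)=\mathcal S\big[z(g-\alpha Au)-z\alpha Aw-\cB(w)\big].
\]
For $w\in X$, we have $|w|_{3/2}\le\Lambda^{-1/4}|Aw|$. Since $\|u\|\le\sqrt L$ on $[0,\tau]$, inequality \eqref{B4} gives
\begin{equation}\label{Bsmall}
\|B(u,w)+B(w,u)\|_2\le cC_1^{-1/4}\|w\|_X,\qquad\|B(w,\tilde w)\|_2\le c\,\|w\|_X\|\tilde w\|_X .
\end{equation}
Fix $C_1$ so that $cC_SC_1^{-1/4}\le\frac16$. Since $L\ge n$, we also have $\|g-\alpha Au\|_2\le2\sqrt L$. Therefore
\[
\|\mathcal T_z(0)\|_X\le2C_S\sqrt L\,|z| .
\]

Let $\rho=4C_S\sqrt L\,r$, which tends to zero as $n\to\infty$. For large $n$, we have $C_Sr\le\frac16$ and $2cC_S\rho\le\frac16$. Then $\mathcal T_z$ has Lipschitz constant at most $\frac12$ on the ball of radius $\rho$ in $X$, and it maps this ball into itself. Its fixed point satisfies $\|w^z\|_X\le4C_S\sqrt L\,|z|$.

The Picard iterates starting from $0$ are polynomials in $z$. They are adapted, and they are real for real $z$. They converge uniformly on $|z|\le r$, so $w^z$ is holomorphic, adapted, and real for real $z$. By \eqref{hdef}, the same is true of $h^z$. Finally, \eqref{N2}, \eqref{hdef}, and \eqref{Bsmall} give
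\[
\|h^z\|_{L^2(0,n;\ell^2)}\le C\Lambda^a\sqrt L\,|z|\le CL^{2a+1/2}r=CL^{-1/2},
\]
which is at most one for large $n$.
\end{proof}

\section{Sensitivity of the Stationary Measure}\label{secSens}

We call $\psi:V\to\mathbb R$ a \textit{smooth observable} if it is $C^\infty$ and if $\psi$ and each of its derivatives are bounded by a polynomial in $\|u\|$. Examples are the energy, the enstrophy, and the spatially averaged structure functions of even order.

\begin{theorem}\label{thmMain}
Assume \eqref{N1} and \eqref{N2}. Let $\nu>0$, $\alpha\in\mathbb R$, and $f,g\in H$. For real $s$ with $\nu+\alpha s>0$, let $\mu_s$ be the stationary measure for the viscosity $\nu+\alpha s$ and the force $f+sg$. Let $\psi$ be a smooth observable, and let $\Pi=P_{\Lambda_0}$ for some $\Lambda_0\ge\lambda_1$. Then the image of the signed measure $\psi\mu_s$ under $\Pi$ is a $C^\infty$ function of $s$ in the total variation norm. In particular,
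\begin{equation}\label{Fdef}
F(s)=\int\chi(\Pi u)\,\psi(u)\,d\mu_s(u)
\end{equation}
is $C^\infty$ for every bounded Borel function $\chi$ on $\Pi H$.
\end{theorem}

The idea is to approximate $F$ near any point by a function built from the assimilated solution. The approximation error is $e^{-cn}$, while each derivative of the approximation costs only a factor $\exp(C\sqrt n\log n)$.

\begin{proof}
After rescaling $s$, we may assume that $|\alpha|\le1$ and $|g|\le1$. Fix a compact interval of admissible $s$, and choose $\Theta$ to contain the parameters corresponding to a neighborhood of it. We estimate differences of $F$ at a point of this interval, which we relabel as $s=0$. The constants below may depend on $\psi$ and $\Lambda_0$. They are uniform in the chosen point and in $\chi$, subject to $|\chi|\le1$.

Write $\varphi(u)=\chi(\Pi u)\psi(u)$, and take $n$ so large that $\Lambda\ge\Lambda_0$. Let $Z^z$ be the exponential of Lemma~\ref{lemGir} for $h=h^z$ and $T=n$. For real $|s|\le r/2$, define
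\[
Y(s)=\one_{\cG}\,Z^s\,\psi\big(u(n)+w^s(n)\big),\qquad F_n(s)=\E\big[\chi(\Pi u(n))\,Y(s)\big].
\]

\textit{Step 1: $F_n$ is close to $F$.} Let $v=u+w^s$ on $[0,\tau]$, and continue $v$ after $\tau$ as the solution of \eqref{NSE} with parameters $(\nu+\alpha s,f+sg)$. Then \eqref{veq} holds on $[0,n]$. By Lemma~\ref{lemGir},
\[
\E[Z^s\varphi(v(n))]=\int\varphi\,d\cP_n^s(0,\cdot),
\]
where $\cP^s$ is the transition function for the perturbed parameters. On $\cG$, we have $\Pi v(n)=\Pi u(n)$. Hence $F_n(s)=\E[\one_{\cG}Z^s\varphi(v(n))]$.

By Theorem~\ref{thmMoments}, the integrals of $\varphi^2$ against $\cP_n^s(0,\cdot)$ and against $\mu_s$ are bounded independently of $n$ and $s$. Two applications of the Cauchy--Schwarz inequality, together with \eqref{good}, give
\[
\big|\E[\one_{\cG^c}Z^s\varphi(v(n))]\big|\le\big(\E[Z^s\varphi(v(n))^2]\big)^{1/2}\big(\E|Z^s|^2\big)^{1/4}\,\PP(\cG^c)^{1/4}\le Ce^{-cn}.
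\]
Similarly, by Theorem~\ref{thmMix},
\[
\Big|\int\varphi\,d\cP_n^s(0,\cdot)-F(s)\Big|\le C\,\|\cP_n^s(0,\cdot)-\mu_s\|_{TV}^{1/2}\le Ce^{-cn}.
\]
We conclude that
\begin{equation}\label{approx}
|F(s)-F_n(s)|\le Ce^{-cn}\qquad\text{for }|s|\le r/2 .
\end{equation}

\textit{Step 2: derivatives of $F_n$.} Expand $h^z=\sum_kz^kh^{(k)}$. The coefficients are progressively measurable. By \eqref{wbound} and Cauchy's estimate, $\|h^{(k)}\|_{L^2(0,n;\ell^2)}\le r^{-k}$ almost surely. Hence the stochastic integrals $I_k=\int_0^nh^{(k)}\cdot d\beta$ satisfy $\E|I_k|^2\le r^{-2k}$. It follows that $\sum_kz^kI_k$ almost surely converges locally uniformly in $|z|<r$, and that it is a version of $\int_0^nh^z\cdot d\beta$. Thus $Z^z$ has a holomorphic version, and $\E|Z^z|^2\le e$ by Lemma~\ref{lemGir}.

We apply Cauchy's formula on circles of radius $r/4$, together with Minkowski's inequality. For $|s|\le r/2$, this gives
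\[
\big(\E|\partial_s^kZ^s|^2\big)^{1/2}\le C_kr^{-k},\qquad\|\partial_s^kw^s\|_X\le C_kr^{-k}.
\]
By the chain rule,
\[
\big|\partial_s^k\psi(u(n)+w^s(n))\big|\le C_kr^{-k}(1+\|u(n)\|)^{m_k}\quad\text{on }\cG,
\]
for some exponent $m_k$. Leibniz's rule and Theorem~\ref{thmMoments} now give
\begin{equation}\label{Yder}
\E|\partial_s^kY(s)|\le C_kr^{-k}\qquad\text{for }|s|\le r/2 .
\end{equation}
The factor $\chi(\Pi u(n))$ does not depend on $s$. Writing a $k$-th difference as a $k$-fold integral of the $k$-th derivative, we obtain
\begin{equation}\label{Fndiff}
|\Delta_\delta^kF_n(0)|\le C_k(|\delta|/r)^k\qquad\text{for }k|\delta|\le r/2 .
\end{equation}

\textit{Step 3: choice of $n$.} Given $k$ and a sufficiently small $\delta\neq0$, choose the real number $n$ so that $r=|\delta|^{1/2}$. This means that
\[
\log(1/|\delta|)=2(2a+1)K\sqrt n\log n .
\]
The right side is $o(n)$. Hence, for small $\delta$, we have both $e^{-cn}\le|\delta|^k$ and $k|\delta|\le r/2$. By \eqref{approx} and \eqref{Fndiff},
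\[
|\Delta_\delta^kF(0)|\le2^kCe^{-cn}+C_k|\delta|^{k/2}\le C_k'|\delta|^{k/2}.
\]
Taking the supremum over $|\chi|\le1$ gives the same bound, in total variation, for the image of $\psi\mu_s$ under $\Pi$. Lemma~\ref{lemDiff} completes the proof.
\end{proof}

The proof also identifies the first derivative. Let $\xi=\partial_zw^z|_{z=0}$. It solves the sensitivity equation of the assimilated system,
\[
\frac{d\xi}{dt}+\nu A\xi+Q_\Lambda\big[B(u,\xi)+B(\xi,u)\big]=Q_\Lambda(g-\alpha Au),\qquad\xi(0)=0 .
\]
The derivative of the feedback is given, for $\lambda_j\le\Lambda$ and $t\le\tau$, by
\[
h_j^{(1)}=\sigma_j^{-1}\big(\alpha Au-g+B(u,\xi)+B(\xi,u),\,e_j\big),
\]
and it vanishes otherwise.

\begin{corollary}\label{corFormula}
Let $|\alpha|\le1$ and $|g|\le1$, and let $F$ be given by \eqref{Fdef}. Then, as $n\to\infty$,
\[
F'(0)=\E\Big[\one_{\cG}\,\chi(\Pi u(n))\Big(D\psi(u(n))\,\xi(n)-\psi(u(n))\int_0^nh^{(1)}\cdot d\beta\Big)\Big]+O(e^{-cn}).
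\]
\end{corollary}

\begin{proof}
Since $w^0=0$ and $h^0=0$, the expectation equals $\E[\chi(\Pi u(n))Y'(0)]$. Let $0<\delta\le r/2$. By \eqref{Yder}, the expectation differs from $\Delta_\delta F_n(0)/\delta$ by at most $C\delta r^{-2}$. By Theorem~\ref{thmMain}, $F'(0)$ differs from $\Delta_\delta F(0)/\delta$ by at most $C\delta$. By \eqref{approx}, the two difference quotients differ by at most $Ce^{-cn}/\delta$. We take $\delta=e^{-cn/2}$, use that $r^{-1}=e^{o(n)}$, and decrease $c$.
\end{proof}

\section{Conclusion}

We have shown that the stationary statistics of the 2D stochastic Navier--Stokes equations in a no-slip domain are $C^\infty$ functions of the viscosity and of the force, provided that the noise satisfies \eqref{N1} and \eqref{N2}. In particular, these statistics undergo no transition of finite order at any finite Reynolds number. The main device was data assimilation with an incorrect viscosity, whose error and feedback are both proportional to the error in the parameter. Along the way, we proved that the enstrophy has moments of all orders for any additive noise satisfying \eqref{N1}, and we lowered the exponent in the deterministic enstrophy bound from $G^4$ to $G\log G$.

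Some questions remain open. Our coupling observes more modes as $n$ grows, so it does not apply to noise acting on finitely many modes, a case that \cite{HMaj} covers to first order on the torus. The number of observed modes is also too large for Corollary~\ref{corFormula} to be a practical algorithm as it stands. Finally, we do not know whether the response is real-analytic, or whether the enstrophy of no-slip flows obeys a bound that is polynomial in $G$.

\end{document}
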